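# Breaking the Alon–Yuster–Zwick Bound for Triangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alon, Yuster and Zwick showed how to detect and count triangles in an $m$-edge graph in time $m^{2\omega/(\omega+1)+o(1)}$. This is $m^{18/13+o(1)}$ with the current bound $\omega\le 9/4$, and it would be $m^{4/3+o(1)}$ if $\omega=2$. We count the triangles through every edge in randomized time $O(m^{18/13-\varepsilon})$, and in time $O(m^{4/3-\varepsilon})$ if $\omega=2$.

The main tool is a data structure for matrix products. For every $k$ below the dual exponent $\alpha$ and every $q>0$, an $N\times N^k\times N$ product can be preprocessed in truly subquadratic time so that any entry is available in time $O(N^q)$. Alman and Vassilevska Williams proved this for $k<0.1204$. Our range is optimal up to its endpoint.

We also obtain, unconditionally, an $O(n^{5/2-\varepsilon})$ algorithm for the minimum witness product and an $O(m^{4/3-\varepsilon})$ algorithm for output-sensitive sparse Boolean matrix multiplication.

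## 1. Introduction

A product of *shape* $n_1\times n_2\times n_3$ multiplies an $n_1\times n_2$ matrix by an $n_2\times n_3$ matrix. Let $\omega(a,b,c)$ be the exponent of shape $n^a\times n^b\times n^c$ in characteristic zero. Put $\omega(k)=\omega(1,k,1)$, $\omega=\omega(1)$ and $\alpha=\sup\{k:\omega(k)=2\}$. OpenAI [OAI26] proved $\omega\le9/4$. Uznański [Uzn26, Corollary 1.2] extended this to

$$\omega(k)=2\quad(k\le \tfrac12),\qquad \omega(k)\le 1+k+\frac1{4k}\quad(k\ge\tfrac12). \tag{1}$$

Many algorithms balance a dense matrix product against brute force. The prototype is the triangle algorithm of Alon, Yuster and Zwick [AYZ97], whose exponent has since improved only through $\omega$. Chan, Vassilevska Williams and Xu [CVX23], following [LPV20], studied the "intermediate" problems, where this balance gives $n^{5/2}$ even if $\omega=2$. Two examples are the minimum witness product and all-edges monochromatic triangle. The underlying question is whether these balances are inherent.

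The evidence that they are came largely from the APSP and 3SUM hypotheses. Alman and Vassilevska Williams [AV26] refuted both by computing selected entries of an $N\times D\times N$ product in truly subquadratic time. Their algorithm needs $D\le N^k$ with $k<0.1204$, and Majdoddin [Maj26] extended the range to $D\le N^{0.172}$. As [AV26] note, their result removes the evidence of hardness for general sparse triangle problems without giving faster algorithms for them. We give such algorithms.

### Results

*All-edges triangle counting* asks for the number of triangles through each edge of a graph. It includes triangle detection and triangle counting.

**Theorem 1.** Suppose $\omega\le\tau<3$ and $\alpha>2(3-\tau)/(\tau+1)$. Then, for some $\varepsilon>0$, all-edges triangle counting in $m$-edge graphs can be solved with high probability in time $O(m^{2\tau/(\tau+1)-\varepsilon})$. In particular, the time is

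* $O(m^{18/13-\varepsilon})$ unconditionally, since $\tau=9/4$ requires only $\alpha>6/13$;
* $O(m^{4/3-\varepsilon})$ if $\omega=2$, since then $\alpha=1$.

The Strong Triangle Conjecture of [AV14] asserts that the exponent $2\omega/(\omega+1)$ is optimal for detection. Taking $\tau=\omega$ shows that it is false if $\omega=2$, and also if $\omega>11/5$.

In the next two theorems, matrix entries are integers of absolute value $N^{O(1)}$.

**Theorem 2.** For every $0<k<\alpha$ and $q>0$ there is $\varepsilon>0$ such that the following holds. A product of shape $N\times D\times N$ with $D\le N^k$ can be preprocessed deterministically in time $O(N^{2-\varepsilon})$, after which any entry can be computed in time $O(N^q)$.

The proof also works in the arithmetic model over $\mathbb C$. There the threshold $\alpha$ cannot be raised: querying all entries takes time $O(N^{2+q})$ for every $q>0$, which forces $\omega(k)=2$.

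With slower queries we can go slightly beyond the currently known range $k<1/2$.

**Theorem 3.** There is $\varepsilon>0$ such that a product of shape $N\times D\times N$ with $D\le N^{1/2+\varepsilon}$ can be preprocessed deterministically in time $O(N^{2-\varepsilon})$, after which any entry can be computed in time $O(N^{1/2-\varepsilon})$.

For example, this detects a triangle in time $O(n^{2-\varepsilon})$ in a tripartite graph with parts of sizes $n,\sqrt n,n$ and $O(n^{3/2})$ edges. Roditty and Vassilevska Williams [RV12] hypothesized that this is impossible.

**Corollary 4.** For some $\varepsilon>0$, the bounds in the last column hold. The first is deterministic and the others hold with high probability.

| Problem | Best previous bound, using (1) | New bound |
|---|---|---|
| Minimum witness product | $n^{5/2+o(1)}$ [CKL07, Uzn26] | $O(n^{5/2-\varepsilon})$ |
| Boolean product with $m$ nonzeros in input and output together | $m^{4/3+o(1)}$ [ABFK24] | $O(m^{4/3-\varepsilon})$ |
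| All-edges monochromatic triangle | $n^{21/8+o(1)}$ [VWY10] | $O(n^{21/8-\varepsilon})$ |
| The same, if $\omega=2$ | $n^{5/2+o(1)}$ [VWY10] | $O(n^{5/2-\varepsilon})$ |

The previous bounds in the first two rows would not improve even if $\omega=2$. The first row refutes the $n^{5/2-o(1)}$ hardness hypothesis for the minimum witness product discussed in [CVX23].

All our constants $\varepsilon$ are very small, and we do not optimize them.

### The idea

The algorithm of [AV26] prunes one particular matrix multiplication algorithm that has a sparse decoding map. In a general fast algorithm, one output may depend on nearly all multiplications. We show how to use such an algorithm as a black box nonetheless.

Suppose a *batch* of independent products is always queried at a common position. Dense mixing across the batch then does no harm. Lemma 6 exchanges the batch index with some digits of the row and column indices. After the exchange, the black box shortens the inner dimension while mixing only across the batch.

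The price is a Fourier transform on the queried digits. This transform is a sparse matrix plus a matrix of low rank. The sparse part leads to few recursive queries. The low-rank part has polynomially fewer entries than the product, so we tabulate it. It has a longer inner dimension, which costs essentially nothing below the dual exponent.

Lemma 6 is a two-sided version of the separation construction of [OAI26, Proposition 3.1]. We use the equal-sums form of [Uzn26], unequal lengths as in [Lü26], Behrend-style digits, and Bini's interpolation [Bin80]. Lemma 5 rests on the non-rigidity of the Walsh–Hadamard matrix, due to Alman and Williams [AW17]; see [DL19, Alm21] for other Kronecker powers. The new step is to use separation to replace an arbitrary decoding map by a non-rigid one.

## 2. Conventions

We use a word RAM with logarithmic word size and assume inputs are sufficiently large. We write $[n]=\{0,\dots,n-1\}$.

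We use these standard facts (see [LR83]). The function $\omega(a,b,c)$ is symmetric, homogeneous, monotone and convex. For each fixed shape and each $\zeta>0$, recursing on one fixed bilinear algorithm over $\mathbb Q$ achieves $O(n^{\omega(a,b,c)+\zeta})$ operations. Bilinear algorithms remain valid when their entries are matrix blocks.

Section 3 and Proposition 7 work over $\mathbb F_p$. They need $p\equiv1\pmod M$ for a constant power of two $M$, and $p>T$ for a parameter $T=O(\log N)$.

For integer matrices, we run the construction for all primes $p\equiv1\pmod M$ in $(\log^2N,\,2\log^2N]$. For large $N$, these primes exceed $T$ and divide no denominator of the finitely many bilinear algorithms used. By the prime number theorem for progressions, their product is $\exp(\Theta(\log^2N))$. Chinese remaindering therefore recovers the integer answers. The overhead is polylogarithmic and is absorbed by the strict inequalities between exponents below.

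## 3. Two algebraic lemmas

Let $M=2^b$, and let $F_M$ be the $M\times M$ Fourier matrix of a primitive $M$-th root of unity.

**Lemma 5.** For every $\sigma\in(0,1)$ there is $\kappa\in(0,1)$, independent of $M$, such that for all $n$,
$$F_M^{\otimes n}=S+UV,$$
where $S$ has at most $M^{\sigma n}$ nonzeros per row and $U$ has at most $3b\,2^{-\kappa n}M^n$ columns. The three matrices can be computed in $O(bM^{3n})$ operations.

*Proof.* Let $\mathsf h$ be the binary entropy function. Choose $\gamma\in(0,1/8)$ with $\mathsf h(4\gamma)\le\sigma$, and put $\kappa=1-\mathsf h(1/2-\gamma)$.

First let $M=2$. Index rows and columns by subsets $u,v\subseteq[n]$. The $(u,v)$ entry is
$$(-1)^{|u\cap v|}=\sum_{I\subseteq u\cap v}(-2)^{|I|}.$$
Each $I$ contributes a matrix of rank one. Subtract the contributions with $|I|<(1/2-\gamma)n$. Then zero out the rows indexed by sets larger than $(1/2+\gamma)n$, and then the columns indexed by such sets. Each of these three changes has rank at most $2^{(1-\kappa)n}$.

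A remaining nonzero entry has $|u\cap v|\ge(1/2-\gamma)n$ and $|u|,|v|\le(1/2+\gamma)n$, so $|u\triangle v|\le4\gamma n$. Hence each row has at most $2^{\sigma n}$ nonzeros left.

For general $M$, the radix-2 FFT writes $F_M$ as a product of $b$ matrices, each equal to $F_2\otimes I_{M/2}$ up to permuting and scaling rows and columns. So $F_M^{\otimes n}$ is a product of $b$ matrices, each equal in the same sense to $F_2^{\otimes n}\otimes I_{(M/2)^n}$. By the first case, the $i$-th factor is $S_i+L_i$, where $S_i$ has at most $2^{\sigma n}$ nonzeros per row and $\operatorname{rank}L_i\le3\cdot2^{-\kappa n}M^n$.

Take $S=S_1\cdots S_b$. It has at most $2^{\sigma nb}=M^{\sigma n}$ nonzeros per row. Replacing the factors one at a time shows that $F_M^{\otimes n}-S$ has rank at most $\sum_i\operatorname{rank}L_i$. Gaussian elimination gives $U$ and $V$. ∎

Now write $M=A+B$ with positive integers $A,B$. For $\ell\ge1$ put
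$$G=M^\ell,\qquad H=B^\ell,\qquad T=2\ell B^2.$$

Consider $H^2$ independent products $X_{g,h}Y_{g,h}$ of the same shape, indexed by $g,h\in[B]^\ell$. Cut each $X_{g,h}$ into equal blocks of rows $X_{g,h,u}$, and each $Y_{g,h}$ into equal blocks of columns $Y_{g,h,v}$, where $u,v\in[A]^\ell$.

Let $z=(\xi,\psi)$ range over the $G^2$ pairs of length-$\ell$ vectors of $M$-th roots of unity. Write $\xi^v=\prod_i\xi_i^{v_i}$ and $\|g\|^2=\langle g,g\rangle$. For a scalar $t\ne0$ define

$$\widehat X_h(t,z)=\sum_{g',u'}t^{\|g'\|^2+2\langle h,u'\rangle}\,\xi^{g'}\psi^{u'-h}\,X_{g',h,u'},$$

$$\widehat Y_g(t,z)=\sum_{h',v'}t^{\|h'\|^2+2\langle g,v'\rangle}\,\psi^{h'}\xi^{v'-g}\,Y_{g,h',v'}.$$

The matrix $\widehat X_h$ does not depend on $g$, and $\widehat Y_g$ does not depend on $h$. So for fixed $(t,z)$, the $H^2$ products $\widehat X_h\widehat Y_g$ are the blocks of a *single* matrix product.

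Let $\Phi[(u,v),z]=G^{-2}\psi^{-u}\xi^{-v}$. Up to a scalar, $\Phi$ consists of rows of $F_M^{\otimes2\ell}$.

**Lemma 6 (exchange).** There are scalars $\lambda_1,\dots,\lambda_T$ such that for all $g,h,u,v$,
$$X_{g,h,u}Y_{g,h,v}=\sum_{t=1}^T\lambda_t\,t^{-w}\sum_z\Phi[(u,v),z]\;\widehat X_h(t,z)\,\widehat Y_g(t,z),$$
where $w=\|g\|^2+\|h\|^2+2\langle g,v\rangle+2\langle h,u\rangle$.

*Proof.* Expand the sum over $z$. By orthogonality of characters, the term $X_{g',h,u'}Y_{g,h',v'}$ survives exactly when
$$g'+v'\equiv g+v,\qquad h'+u'\equiv h+u\pmod M.$$
All coordinates on both sides lie in $[M]$, so these congruences are equalities. Substituting $v'=v+g-g'$ and $u'=u+h-h'$, the exponent of $t$ on a surviving term is
$$\|g'\|^2+2\langle g,v'\rangle+\|h'\|^2+2\langle h,u'\rangle=w+\|g-g'\|^2+\|h-h'\|^2.$$

Thus $t^{-w}$ times the sum over $z$ is a polynomial in $t$ of degree less than $T$. Its constant term comes only from $g'=g$ and $h'=h$, which force $u'=u$ and $v'=v$. So the constant term is $X_{g,h,u}Y_{g,h,v}$. Take $\lambda_t$ to be the Lagrange coefficients that recover the value at $0$ from the values at $1,\dots,T$. ∎

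## 4. The data structure

Let $\mathrm{MM}(n,d)$ denote the cost of the arithmetic algorithm we use for a full product of shape $n\times d\times n$.

**Proposition 7.** Fix $a\in(0,1]$ with $\omega(a)=2$, a number $\sigma\in(0,1/2)$, and an integer $L\ge1$. There are a power of two $M=A+B$ with $M^{1-\sigma}\le B\le A$ and a constant $\theta>0$ with the following property.

For positive integers $\ell,n_0,d_0$ put
$$G=M^\ell,\quad H=B^\ell,\quad E=\lfloor H^a\rfloor,\quad n_j=n_0A^{\ell j},\quad d_j=d_0E^j,$$
$$\mu=\max_{0\le j<L}\frac{\mathrm{MM}(n_j,\,G^3d_j)}{n_j^2}.$$
Then a product of shape $Hn_L\times d_L\times Hn_L$ can be preprocessed in time
$$O\!\left((Hn_L)^2\left(G^{-\theta}\mu+G^{11}\,\frac{d_0}{n_0}\right)\right),$$
after which any entry can be computed in time $O(G^{11+3\sigma L}d_0)$. The implied constants depend only on $a,\sigma,L$.

*Proof.* **Constants.** Choose, in this order:

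1. $\kappa$ from Lemma 5 for the given $\sigma$.
2. A power of two $C\ge2$ with $(1-1/C)^{-2L}\le2^{\kappa/2}$.
3. A power of two $M$ with $M^\sigma\ge C$. Set $B=M/C$ and $A=M-B$.
4. $\zeta\in(0,\sigma]$ with $M^{\zeta L}\le2^{\kappa/2}$.

Lemma 5 gives $\Phi=S+UV$, where $S$ has at most $G^{2\sigma}$ nonzeros per row and $U$ has $r=O(2^{-2\kappa\ell}G^2)$ columns.

Since $\omega(a)=2$, there is a bilinear algorithm $\mathcal A$ for shape $H\times E\times H$ with $R=O(H^{2+\zeta/2})$ multiplications. Put
$$J=T\lceil R/H^2\rceil=O(G^\zeta),\qquad \Lambda=J\,(M/A)^{2\ell}.$$
Choices 2 and 4 give
$$\Lambda^L=O(2^{\kappa\ell}). \tag{2}$$
The matrices $S,U,V$, the scalars $\lambda_t$ and the coefficients of $\mathcal A$ can be written down in time $O(G^{10})$.

**Batches.** A *level-$j$ batch* consists of $H^2$ products of shape $n_j\times d_j\times n_j$. A query to a batch specifies one position and returns the entry at that position in all $H^2$ products.

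Cutting the given product into $H\times H$ blocks makes it a level-$L$ batch. So it suffices to build a data structure for batches. Let $P_j$ and $Q_j$ be its preprocessing and query times at level $j$.

At level $0$ we store the factors and answer by inner products. Thus $P_0=O(H^2n_0d_0)$ and $Q_0=O(H^2d_0)$.

**Preprocessing a level-$(j+1)$ batch.** Index and cut the factors as in Lemma 6, so that each $X_{g,h,u}$ is an $n_j\times d_{j+1}$ matrix.

(a) Compute all matrices $\widehat X_h(t,z)$ and $\widehat Y_g(t,z)$ for $1\le t\le T$.

(b) For all $t,g,h$ and $i\in[r]$, compute and store the $n_j\times n_j$ matrix
$$Z_{t,g,h,i}=\sum_zV[i,z]\;\widehat X_h(t,z)\,\widehat Y_g(t,z).$$
By concatenating the factors over $z$, this is one product with inner dimension $G^2d_{j+1}\le G^3d_j$.

(c) For each $(t,z)$, stack the matrices $\widehat X_h(t,z)$ vertically and the matrices $\widehat Y_g(t,z)$ horizontally. Cut the inner dimension into $E$ parts. This gives a block product of shape $H\times E\times H$. Apply the input linear maps of $\mathcal A$ to the blocks, obtaining the factors of $R$ products of shape $n_j\times d_j\times n_j$. Do not multiply them. Arrange them into $\lceil R/H^2\rceil$ level-$j$ batches, padding with zeros, and preprocess these recursively.

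**Querying a level-$(j+1)$ batch.** A position consists of block indices $(u,v)$ and a position $(x,y)$ within the block. By Lemma 6 and $\Phi=S+UV$, the answer for product $(g,h)$ is

$$\sum_{t=1}^T\lambda_tt^{-w}\left(\sum_zS[(u,v),z]\,\big(\widehat X_h(t,z)\widehat Y_g(t,z)\big)[x,y]+\sum_{i\in[r]}U[(u,v),i]\,Z_{t,g,h,i}[x,y]\right). \tag{3}$$

The entries of $Z$ are stored. At most $G^{2\sigma}$ values of $z$ have $S[(u,v),z]\ne0$, and this set does not depend on $(g,h)$. For each such $z$ and each $t$, query the batches built for $(t,z)$ at position $(x,y)$. This returns the $(x,y)$ entry of all $R$ products. The output linear map of $\mathcal A$ converts these into $(\widehat X_h\widehat Y_g)[x,y]$ for all $g,h$ at once. We can then evaluate (3) for every $(g,h)$.

**Query time.** The work outside the recursive calls is generously bounded by $O(G^{10})$, so
$$Q_{j+1}\le JG^{2\sigma}Q_j+O(G^{10}).$$
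Since $J=O(G^\sigma)$, we get $Q_L=O(G^{10+3\sigma L}d_0)$.

**Preprocessing time.** Step (a) and forming the factors in (b) and (c) cost $O(G^{10}n_jd_j)$. Step (c) creates $JG^2$ batches. Therefore
$$P_{j+1}\le JG^2P_j+O(TH^2r\,\mu\, n_j^2)+O(G^{10}n_jd_j).$$

Put $\pi_j=P_j/(Hn_j)^2$. We have $n_{j+1}=A^\ell n_j$ and $T\le J$. Also $d_j/n_j\le d_0/n_0$, because $E\le H\le A^\ell$. Dividing the recurrence by $(Hn_{j+1})^2$ gives
$$\pi_{j+1}\le\Lambda\pi_j+O(\Lambda\,2^{-2\kappa\ell}\mu)+O(G^{10}d_0/n_0),\qquad \pi_0=O(d_0/n_0).$$
By (2) and $2^{\kappa\ell}\le G$,
$$\pi_L=O\big(\Lambda^L(2^{-2\kappa\ell}\mu+G^{10}d_0/n_0)\big)=O\big(2^{-\kappa\ell}\mu+G^{11}d_0/n_0\big).$$
Take $\theta=\kappa/\log_2M$. ∎

### Proof of Theorem 2

Fix a rational $a$ with $k<a<\alpha$, and an integer $K\ge\max(12,3/a)$. Choose $\sigma$ small and then $L$ large so that
$$a(1-\sigma)L>k(K+L+1),\qquad 11+3\sigma L<q(1-\sigma)L. \tag{4}$$

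Apply Proposition 7 with $n_0=G^K$ and $d_0=1$. The outer dimension is $N'=Hn_L=(BM^KA^L)^\ell$, and
$$G^{(1-\sigma)L}\le N'\le G^{K+L+1}.$$
Take the least $\ell$ with $N'\ge N$. Then $N'=O(N)$ and $G\ge N^{1/(K+L+1)}$.

We have $d_L=\Omega(G^{a(1-\sigma)L})$. The first inequality of (4) therefore gives $d_L\ge N^k$, so the input fits after padding with zeros. The second inequality gives query time $O(N^q)$.

For every $j$,
$$G^3d_j\le G^{aK}H^{aj}\le n_j^{\,a}.$$
Since $\omega(a)=2$, we can achieve $\mu=O(N^{\zeta'})$ for any fixed $\zeta'>0$. Choose $\zeta'$ so that $\mu=O(G^{\theta/2})$. Also $G^{11}d_0/n_0\le G^{-1}$. The preprocessing time is $O(N^2(G^{-\theta/2}+G^{-1}))=N^{2-\Omega(1)}$. ∎

### Proof of Theorem 3

By (1), for $x\ge0$,
$$\omega(\tfrac12+x)\le2+\frac{2x^2}{1+2x}\le2+2x^2. \tag{5}$$
We apply the recursion to only a small fraction of the digits. The saving is linear in this fraction, while the loss in (5) is quadratic.

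Use Proposition 7 with $a=1/2$, $\sigma=1/20$ and $L=40$. This fixes $M$ and $\theta$. Let $0<\rho<1/300$, choose $\ell$ with $G=\Theta(N^\rho)$, and set
$$n_0=\lceil N/(HA^{\ell L})\rceil,\qquad d_0=\lceil N^{1/2+\rho}/E^L\rceil.$$
Then $Hn_L\ge N$ and $d_L\ge N^{1/2+\rho}$, and both inequalities are tight up to constant factors. Since $E^L=\Omega(G^{19})$, the query time is $O(G^{17}d_0)=O(N^{1/2-\rho})$.

For all $j$ we have $n_j=\Omega(N^{1-41\rho})$ and $G^3d_j=O(N^{1/2+4\rho})$. Hence $G^3d_j\le n_j^{1/2+30\rho}$. By (5) we can achieve $\mu=O(N^{2000\rho^2})$. The preprocessing time is
$$O\big(N^{2-\theta\rho+2000\rho^2}+N^{3/2+53\rho}\big).$$
This is truly subquadratic once $\rho<\theta/2000$. ∎

We also need the transposed form of both theorems.

**Corollary 8.** Let $Z$ be an $N\times N$ matrix given by its $s$ nonzero entries, and let $Y$ be a $D\times N$ matrix, both with polynomially bounded integer entries. In the setting of Theorem 2, $ZY^{\mathsf T}$ can be computed in time $O(N^{2-\varepsilon}+sN^q)$. In the setting of Theorem 3, it can be computed in time $O(N^{2-\varepsilon}+sN^{1/2-\varepsilon})$.

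*Proof.* The data structure never branches on or divides by a value that depends on the matrix entries. For each prime $p$, preprocessing followed by $s$ queries therefore yields an arithmetic circuit for
$$\sum_{i,j}Z[i,j]\,(XY)[i,j].$$
Its gradient with respect to $X$ is $ZY^{\mathsf T}$. By Baur and Strassen [BS83], one backward pass through a circuit evaluates its gradient in time proportional to its size. ∎

## 5. Triangles

We split the possible third vertices into small groups. Each group generates few paths of length two, so their endpoints can be hashed into a small matrix with few collisions. This is a Count-Min sketch [CM05] of a matrix product, in the spirit of [Pag13]. Computing the whole sketch would only match brute force, but we need few of its entries.

**Lemma 9.** Let $0<\delta<1/2$ and $2-4\delta<\alpha$. There is $\beta\in(0,1)$ such that all-edges triangle counting takes time $O(m^{1+\delta-\beta})$, with high probability, on graphs with at most $m$ edges, at most $n=\lceil2m^{1-\delta+\beta}\rceil$ vertices, and maximum degree at most $\Delta=m^{\delta+\beta}$.

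*Proof.* **Parameters.** Fix $k$ with $2-4\delta<k<\alpha$. Choose $\gamma>0$ so small that
$$1+2\gamma-2\delta<k(\tfrac12+\gamma),\qquad2\gamma<\delta,\qquad\delta+2\gamma<\tfrac12.$$
Put $N=\lceil m^{1/2+\gamma}\rceil$. Then $mN^\gamma\le N^{2-\gamma}$. By Theorem 2 with $q=\gamma$, there is $\varepsilon_0\in(0,1-k]$ such that any $m$ entries of an $N\times N^k\times N$ product can be computed in time $O(N^{2-\varepsilon_0})$.

Now set $\beta=\min(\gamma,\varepsilon_0/10)$ and $D=\lfloor N^2/(16\Delta^2)\rfloor$. The three conditions on $\gamma$ give, respectively,
$$D\le N^k,\qquad D\le n,\qquad N\Delta\le m.$$
Also $N/\Delta\ge m^{1/2-\delta}$, so both $N/\Delta$ and $D$ are $m^{\Omega(1)}$.

**Grouping.** Assign each vertex independently and uniformly to one of $\lceil2n/D\rceil$ groups. The expected size of a group is at most $D/2$. Since $n\Delta\ge m$, the expected number of neighbors of a given vertex in a given group is at most
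$$\frac{\Delta D}{2n}\le\frac{N^2}{32\,n\Delta}\le\frac{N^2}{32m}\le\frac N{32\Delta}.$$
By Chernoff bounds, with high probability every group has at most $D$ vertices, and every vertex has at most $N/(16\Delta)$ neighbors in each group. Fix such a partition.

**One group.** Let $\Gamma$ be a group. Choose independent random functions $f,f'$ from the vertices to $[N]$. For $c\in\Gamma$ define
$$X[x,c]=|\{i\sim c:f(i)=x\}|,\qquad Y[c,y]=|\{j\sim c:f'(j)=y\}|.$$
These matrices take time $O(ND)=O(N^{1+k})$ to build. Orient the edges arbitrarily, and compute $(XY)[f(i),f'(j)]$ for every edge $(i,j)$. The total time is $O(N^{2-\varepsilon_0})$.

The computed entry counts the triples $(i',c,j')$ with $c\in\Gamma$, $i'\sim c\sim j'$, $f(i')=f(i)$ and $f'(j')=f'(j)$. The triples with $(i',j')=(i,j)$ are exactly the triangles on $ij$ whose third vertex lies in $\Gamma$. The remaining triples are of two kinds.

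* At most $D\Delta^2$ have $i'\ne i$ and $j'\ne j$. Each is counted with probability $1/N^2$.
* At most $2\cdot\frac N{16\Delta}\cdot\Delta=N/8$ satisfy exactly one of $i'=i$ and $j'=j$. Each is counted with probability $1/N$.

So the entry is never too small, and its expected excess is at most $3/16$. It is therefore exact with probability at least $13/16$. Repeat $O(\log m)$ times with fresh $f,f'$ and take the minimum for each edge. With high probability, all the minima are exact. Summing them over the groups gives the answers.

**Time.** The total is
$$O\!\left(\frac nD\,N^{2-\varepsilon_0}\log m\right)=O(n\Delta^2N^{-\varepsilon_0}\log m)=O(m^{1+\delta+3\beta-\varepsilon_0/2}\log m),$$
which is $O(m^{1+\delta-\beta})$. ∎

### Proof of Theorem 1

Put $\delta=(\tau-1)/(\tau+1)\in[1/3,1/2)$. Then
$$1+\delta=\tau(1-\delta)=\frac{2\tau}{\tau+1},\qquad2-4\delta=\frac{2(3-\tau)}{\tau+1}<\alpha.$$
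Take $\beta$ from Lemma 9. We choose $\eta\in(0,\beta]$ at the end.

**Low degrees.** List the triangles containing a vertex of degree at most $m^{\delta-\eta}$ by testing all pairs of neighbors of each such vertex. Add each triangle once to the counts of its three edges. This takes time $O(m^{1+\delta-\eta}\log m)$.

Delete these vertices. At most $n=\lceil2m^{1-\delta+\eta}\rceil$ vertices remain. Let $Z$ be the adjacency matrix of the remaining graph.

**Medium degrees.** Let $W$ be the set of remaining vertices of degree more than $m^{\delta+\beta}$. Lemma 9 counts, for each edge, the remaining triangles that avoid $W$. This takes time $O(m^{1+\delta-\beta})$.

**High degrees.** We have $|W|\le2m^{1-\delta-\beta}\le n^{1-\beta}$. Let $Z_W$ consist of the columns of $Z$ indexed by $W$.

For an edge with an endpoint in $W$, the missing count is an entry of $ZZ_W$. For any other edge, it is an entry of $Z_WZ_W^{\mathsf T}$. We claim that these entries can be computed in time $O(n^{\tau-c})$ for some $c>0$ independent of $\eta$.

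* If $\tau>2$, compute both products in full. By symmetry and convexity, their exponent is at most $\omega(1-\beta)\le(1-\beta)\tau+2\beta<\tau$.
* If $\tau=2$, then $\alpha=1$ and $m\le n^{3/2}$. Take $k=1-\beta$ and $q=1/4$. Use Corollary 8 for $ZZ_W$, and Theorem 2 for the at most $m$ required entries of $Z_WZ_W^{\mathsf T}$. The time is $O(n^{2-\varepsilon'}+n^{7/4})$, where $\varepsilon'>0$ depends only on $\beta$.

Finally choose $\eta$ so small that $(\tau-c)(1-\delta+\eta)<\tau(1-\delta)$. All three steps then have exponent strictly below $1+\delta=2\tau/(\tau+1)$. ∎

## 6. Proof of Corollary 4

Let $\varepsilon_0\le1/4$ be a constant for which Theorem 3 holds.

### Minimum witness product

Given Boolean $n\times n$ matrices $X,Y$, we must find for each $(i,j)$ the least $c$ with $X[i,c]=Y[c,j]=1$. Assume $n$ is a power of two. Put $\eta=\varepsilon_0/2$, and let $D_+$ and $D_-$ be $n^{1/2+\eta}$ and $n^{1/2-\eta}$ rounded down to powers of two.

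For an interval $I$ of inner indices, let $P_I$ be the integer product restricted to $I$. Then $I$ contains a witness for $(i,j)$ exactly when $P_I[i,j]>0$.

1. Compute $P_I$ in full for each dyadic interval of length $D_+$. By (5), this takes time $O(n^{5/2-\eta+3\eta^2})$. Record for each pair the first such interval containing a witness, if there is one.
2. Preprocess $P_I$ by Theorem 3 for all dyadic intervals with length between $D_-$ and $D_+$. There are $O(n^{1/2+\eta})$ of them, so this takes time $O(n^{5/2+\eta-\varepsilon_0})$.
3. For each pair, use $O(\log n)$ queries to descend to the first interval of length $D_-$ containing a witness, and scan that interval. This takes time $O(n^{5/2-\varepsilon_0}\log n+n^{5/2-\eta})$ in total.

Every exponent is below $5/2$. ∎

### Sparse Boolean matrix multiplication

Let $X$, $Y$ and their Boolean product have $m$ nonzeros in total. Discard empty rows and columns. We first apply the densification argument of [ABFK24].

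Replace consecutive pairs of rows of $X$ by their OR, and compute the resulting product recursively. The number of nonzeros does not increase, and the recursion has depth $O(\log m)$. The result gives, for each row $i$, a set $W_i$ containing the support of row $i$ of $XY$, with $\sum_i|W_i|\le2m$. We need not know $m$ in advance, since the input size plus $\sum_i|W_i|$ can play its role below.

For each power of two $z$, consider the $O(m/z)$ rows with $z/2<|W_i|\le z$. Hash the columns of $Y$ into $2z$ buckets and take the OR of each bucket. With probability at least $1/2$, a given $j\in W_i$ is the only element of $W_i$ in its bucket. In that case the hashed product reveals entry $(i,j)$. We repeat the hashing $O(\log m)$ times.

It remains to compute polylogarithmically many products of shape $x\times y\times z$, with $xz=O(m)$ and $O(m)$ nonzeros in each factor. After transposing if necessary, $x=O(m^{1-s})$ and $z=O(m^s)$ for some $s\le1/2$.

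Let $\eta>0$ be small. Process directly every inner index whose column in the left factor has at most $m^{1/3-\eta}$ nonzeros. This costs $O(m^{4/3-\eta})$ and leaves $y=O(m^{2/3+\eta})$. There are three cases.

* If $s\le1/3-\eta$, direct multiplication costs $O(mz)=O(m^{4/3-\eta})$.
* If $1/3-\eta<s\le1/3+\varepsilon_0/2$, choose $N=\Theta(m^{2/3+\eta})$ with $N\ge x,y$. Then $z\le N^{1/2+\varepsilon_0}$. Corollary 8 gives time $O(N^{2-\varepsilon_0}+mN^{1/2-\varepsilon_0})=m^{4/3-2\varepsilon_0/3+O(\eta)}$.
* If $s>1/3+\varepsilon_0/2$, multiply densely. The function $\varphi(s)=\omega(1-s,2/3,s)$ is convex. By (1), $\varphi(1/3)=\frac23\omega(1/2)=4/3$ and $\varphi(1/2)=\frac12\omega(4/3)\le121/96$. Hence $\varphi(s)\le4/3-\varepsilon_0/5$. Rounding $s$ to a grid of spacing $\eta$, finitely many algorithms suffice, and the time is $m^{4/3-\varepsilon_0/5+O(\eta)}$.

For small enough $\eta$, every exponent is below $4/3$. ∎

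### All-edges monochromatic triangle

Given an edge-colored $n$-vertex graph, we must decide for each edge whether it lies in a monochromatic triangle. Let $\tau$ satisfy the hypotheses of Theorem 1, and let $e\in(1,\,2\tau/(\tau+1))$ be an exponent it provides. Put $t=n^{\tau/e}$.

Apply Theorem 1 to each color class with at most $t$ edges, repeating $O(\log n)$ times and taking majorities. The class sizes sum to at most $n^2$, so this costs $O(n^2t^{e-1}\log n)$. Apply dense matrix multiplication to the at most $n^2/t$ other classes.

Both parts have exponent at most $2+\tau-\tau/e$, up to an arbitrarily small constant. Since $\tau/e>(\tau+1)/2$, this is strictly less than $(3+\tau)/2$. Take $\tau=9/4$, or $\tau=2$ if $\omega=2$. ∎

## 7. What remains open

For $n$-vertex graphs of degree $\sqrt n$, Lemma 9 with $\delta=1/3$ gives time $O(n^{2-\varepsilon})$ as soon as $\alpha>2/3$. We do not obtain this unconditionally.

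If the true value of $\omega$ lies in $(2,11/5]$, our bound $O(m^{18/13-\varepsilon})$ still holds. Beating $2\omega/(\omega+1)$ by Theorem 1 would then require a better lower bound on $\alpha$.

We obtain no improvement for the dominance, equality or max-min products, which also belong to the intermediate class of [CVX23].
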